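\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The sharp regularity of the axis]
{The blow up set of a sequence of embedded minimal disks; The sharp regularity of the axis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper finds the optimal regularity of the set along which the curvatures of embedded minimal disks in $\RR^3$ can blow up. White showed that this set lies in a $C^1$ curve and asked whether it lies in a $C^{1,1}$ curve, \cite{Wh}. We show that it need not, and that it fails to by exactly a double logarithm.

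Let $\Sigma_j$ be properly embedded minimal disks in an open set $U\subset\RR^3$. After passing to a subsequence, there is a relatively closed set $K\subset U$, the \emph{blow up set}, with two properties. Each point of $K$ is a limit of points of $\Sigma_j$ where $|A|\to\infty$. On $U\setminus K$ the curvatures are locally bounded and the $\Sigma_j$ converge to a minimal lamination $\cL$. Further subsequences have the same $K$ and $\cL$.

\begin{Thm}\label{t:main}
There exist $c,C>0$ so: Every blow up set $K$ carries a field of lines $\nu$ such that if $p,q\in K$, $B_R(p)\subset U$, and $0<h=|p-q|\leq cR$, then
\begin{equation}\label{e:main}
\angle(\nu(p),\nu(q))\leq C\,\frac hR\,,\qquad
\dist(q-p,\nu(p))\leq C\,\frac{h^2}{R}\,\log\log\frac Rh\,.
\end{equation}
\end{Thm}

For small $t>0$ set $\omega(t)=t\log\log(1/t)$.

\begin{Cor}\label{c:main}
Near each of its points, $K$ is contained in an embedded curve whose unit tangent has modulus of continuity $C\omega$. In particular, this curve is $C^{1,\alpha}$ for every $\alpha<1$.
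\end{Cor}

The double logarithm cannot be removed or replaced by anything smaller:

\begin{Thm}\label{t:ex}
There exist $c>0$ and properly embedded minimal disks in $B_1$ whose blow up set contains $0$, line segments $I_k$ with endpoints $p_k\to0$, and points $q_k$, so: The distances $h_k=|p_k-q_k|$ are positive and tend to $0$, and the distance from $q_k$ to the line through $I_k$ is at least $c\,h_k\,\omega(h_k)$.
\end{Thm}

A $C^1$ embedded curve that contains this set near $0$ is tangent to $I_k$ at $p_k$. Its unit tangent therefore cannot have modulus $o(\omega)$, and the curve is not $C^{1,1}$.

Colding and Minicozzi proved in \cite{CM2} that if the disks are proper in balls that exhaust $\RR^3$ and $K\neq\emptyset$, then $\cL$ is part of a foliation and $K$ is a Lipschitz curve. Meeks, \cite{Me}, showed that whenever the limit is a foliation this curve is orthogonal to the leaves, and hence $C^{1,1}$. Conversely, Meeks and Weber, \cite{MeWe}, bent helicoids along any $C^{1,1}$ curve. In a fixed ball the limit need not be a foliation and $K$ can have gaps. It can be a point, \cite{CM4}, a finite set, \cite{De}, a segment, \cite{Kh}, or any closed subset of a line, \cite{HoW}, \cite{Kl}. The best general result that we know of is the $C^1$ theorem of \cite{Wh}. The loss in Theorem \ref{t:ex} happens in the gaps.

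The proofs grow out of an idea from \cite{CM1} (see also \cite{CM3}). Off its axis an embedded disk is a multi-valued graph. The separation between the sheets is a positive solution of an elliptic equation on a many-sheeted cover, so it varies far more slowly than the distance to the axis. Between two points of $K$ at distance $h$, the separations add up to at most $Ch$. The cover of the annulus $h<r<1$ is conformally a strip of width $\log(1/h)$, and at distance $d$ from its edges the separation must then be at most $Ch/d$. Integrating across the strip gives $h\log\log(1/h)$. This is the vertical force that the sheets near $p$ can exert on those near $q$. If the two families of sheets meet at an angle of order $h$, then the force has a horizontal component of order $h\,\omega(h)$, and it is balanced by a sideways shift of the axis.

There are three parts and an appendix. Part \ref{p:1} uses the extension theorem of \cite{CM1} to describe the disks near a point of $K$. The facts there are largely known, cf. \cite{CM2}, \cite{Me}, \cite{Wh}, and we prove them in the form that we need. Part \ref{p:2} bounds the shift of the axis and proves Theorem \ref{t:main}. Part \ref{p:3} constructs the examples and is independent of the other two.

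We write points as $X=(z,x_3)$ with $z=x_1+ix_2=re^{i\theta}$. Balls in $\RR^3$ are $B_s(x)$ and disks about $0$ in $\{x_3=0\}$ are $D_s$. The unit normal of $\Sigma_j$ is $\nn$, with third component $\nn_3$, and $A$ is the second fundamental form. The \emph{slope} of a surface is the norm of its gradient as a graph over $\{x_3=0\}$. An $N$-valued graph over an annulus is a graph over the part $|\theta|\leq N\pi$ of its universal cover. We write $a\lesssim b$ when $a\leq Cb$ for a constant $C$ that does not depend on the parameters being varied, and $a\approx b$ when $a\lesssim b\lesssim a$.

\setcounter{part}{0}
\numberwithin{section}{part}
\renewcommand{\thepart}{\Roman{part}}

\part{The axis and the leaves through it}\label{p:1}

By a \emph{union of disks} in a ball we mean a properly embedded minimal surface whose components are disks. By the convex hull property, $\Sigma_j$ meets every ball with closure in $U$ in a union of disks.

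\section{Blow ups have parallel axes}

We will use two known theorems. The first is theorem 0.3 of \cite{CM1}.

\begin{Thm}\label{t:ext}
\cite{CM1}. Given $\tau>0$, there exist $N,\Omega,\epsilon>0$ so: Suppose that $\Omega r_0<1<R_0/\Omega$ and $\Sigma$ is a properly embedded minimal disk in $B_{R_0}$. Any $N$-valued graph in $\Sigma\cap\{|x_3|\leq\epsilon|z|\}$ over $D_1\setminus D_{r_0}$ with slope $\leq\epsilon$ has its middle sheet inside a $2$-valued graph in $\Sigma$ over $D_{R_0/\Omega}\setminus D_{r_0}$ with slope $\leq\tau$.
\end{Thm}

The second combines theorem 0.1 and corollary 0.4 of \cite{CM2}, the uniqueness of the helicoid, \cite{MeR}, and the orthogonality theorem of \cite{Me}. (The corollary shows that only one component stays in a bounded region.)

\begin{Thm}\label{t:cpt}
Let $S_j$ be a union of disks in $B_{R_j}$, where $R_j\to\infty$, with $|A|\geq1$ at some point of $\overline{B_1}$. A subsequence satisfies one of the following.
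\begin{enumerate}
\item[(H)] It converges smoothly, with multiplicity one, to a helicoid.
\item[(F)] The curvature blows up at every point of a line. Off the line, $S_j$ consists of two multi-valued graphs that spiral around it and converge smoothly to the foliation by planes orthogonal to it.
\end{enumerate}
\end{Thm}

In both cases the limit has an \emph{axis}. Now let $\Sigma_j$ be unions of disks in $B_1$. A \emph{blow up at $0$} is a limit, as in Theorem \ref{t:cpt}, of $(\Sigma_j-x_j)/r_j$, where $x_j\to0$, $r_j\to0$, and $|A|\geq1/r_j$ at some point of $\overline{B_{r_j}(x_j)}$. If $0\in K$, then the usual point picking argument gives a blow up at $0$ of type (H).

\begin{Lem}\label{l:par}
Two blow ups at $0$ along the same subsequence have parallel axes.
\end{Lem}

\begin{proof}
Let $e$ be the direction of the axis of a blow up, fix $\tau>0$, and take $N,\Omega,\epsilon$ from Theorem \ref{t:ext}. In both (H) and (F), the rescaled surfaces contain $N$-valued graphs as in that theorem over a fixed large annulus in a plane orthogonal to $e$. Hence $\Sigma_j$ contains a $2$-valued graph of slope $\leq\tau$ over $e^\perp$, which starts within $o(1)$ of the origin and extends to radius $1/(2\Omega)$.

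If a second blow up has a different direction $e'$, choose $\tau$ much smaller than the angle between the axes. The two $2$-valued graphs then cross transversally near the points of $e^\perp\cap e'^\perp$ of norm $1/(4\Omega)$. This contradicts embeddedness.
\end{proof}

\section{The axis}

Suppose that $0\in K$ and $B_1\subset U$. Pass to a subsequence that has a blow up at $0$ of type (H), and rotate so that its axis is vertical.

\begin{Pro}\label{p:axis}
Given $0<\eta<1/10$, there exists $\lambda=\lambda(\eta)>0$ so that the following hold in $Z=\{|z|\leq\lambda,\ |x_3|\leq\lambda\}$ for $j$ large.
\begin{enumerate}
\item $\gamma_j=\Sigma_j\cap Z\cap\{\nn_3=0\}$ is a smooth arc $z=c(x_3)$, $|x_3|\leq\lambda$, with $|c'|\leq\eta$. Along it, $d\nn_3\neq0$.
\item The function $f=|z-c(x_3)|$ satisfies $|\langle\nabla f,\nn\rangle|\leq\eta$ on $\Sigma_j\cap Z\setminus\gamma_j$.
\item For each $\delta>0$ and $j\geq j(\delta)$, the slope of $\Sigma_j$ is at most $\eta$ in $Z\cap\{|z|\geq\delta,\ |x_3|\leq|z|/\eta\}$.
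\item Each point of $K$ in the interior of $Z$ is a limit of points of $\gamma_j$.
\end{enumerate}
\end{Pro}

\begin{proof}
Near any point of $K$ there is a blow up of type (H), and a helicoid has points with $\nn_3=0$ and $d\nn_3\neq0$. This gives (4).

We prove the rest by contradiction. If a claim fails for arbitrarily small $\lambda$, choose one surface of very large index from each offending sequence. This gives a new sequence $\Sigma_j$ that still has a vertical helicoid as a blow up at $0$, and where the claim fails at points $x_j\to0$. By Lemma \ref{l:par}, all of its blow ups at $0$ have vertical axis. Let $r_j$ be the least $r$ such that $|A|\geq1/r$ somewhere in $\overline{B_r(x_j)}$. Then $r_j\to0$. If the blow up for $(x_j,r_j)$ has type (F), then the origin is not on its axis, so $|\nn_3(x_j)|\to1$.

Suppose that $\nn_3(x_j)=0$. The blow up is then a vertical helicoid, on which $\nn_3$ vanishes exactly along the axis and to first order. Thus, on the scale $r_j$, the set $\{\nn_3=0\}$ is a single regular curve whose tangent tends to the vertical. If $x_j'\to0$ is another point of this set at the same height, then $|x_j-x_j'|\geq r_j$, so we can blow up with this distance as the scale. In both (H) and (F), the two points converge to points of the vertical axis with the same height and at distance one, which is absurd. Together with (4), this gives (1). We may assume that it holds with $\eta/2$ in place of $\eta$.

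For (2), blow up with $(x_j,r_j)$. In case (F), $\limsup|\langle\nabla f,\nn\rangle|(x_j)\leq\eta/2$. In case (H), $\gamma_j$ converges smoothly to the axis, and the horizontal directions pointing away from the axis are tangent to the helicoid. Hence $\langle\nabla f,\nn\rangle(x_j)\to0$.

For (3), choose the indices so large that $|A|\geq j/|x_j|$ somewhere in $B_{|x_j|/j}$, and rescale about $0$ by $|x_j|$. The limit has type (F), its axis is the $x_3$-axis, and $x_j/|x_j|$ stays away from this axis. So the slope at $x_j$ tends to $0$.
\end{proof}

By (1), $z-c(x_3)$ is $\nn_3$ times a smooth nonvanishing function on $\Sigma_j\cap Z$. Thus $f$, taken with the sign of $\nn_3$, is smooth there, and by (2) its gradient on $\Sigma_j$ has norm at least $1-\eta$. We call its gradient lines \emph{rays}. Two rays leave each point $x\in\gamma_j$, one on each side. They stay within angle $O(\eta)$ of the horizontal direction pointing away from $x$. Every point of $\Sigma_j\cap\frac12Z$ is joined to $\gamma_j$ by a ray of length at most $2f$.

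\section{The leaf through a point of $K$}

\begin{Lem}\label{l:leaf}
For $\eta$ small, there exists $\lambda_0=\lambda_0(\eta)>0$ so: There is a minimal graph $L$ of a function $\ell$ on $D_{\lambda_0}$ with $\ell(0)=0$, $\nabla\ell(0)=0$, and $|\nabla\ell|\leq\eta$, such that $L\setminus\{0\}$ lies in a leaf of $\cL$. Moreover, $L$ contains every path in a leaf of $\cL$ that lies in $\{|x_3|\leq|z|\}$ and whose projection is parametrized by $r=|z|\in(0,\lambda_0)$ with speed $\leq2$.
\end{Lem}

\begin{proof}
By (3), the region $Z\cap\{0<|z|,\ |x_3|<|z|/\eta\}$ has no points of $K$ in its interior, and there the leaves have slope $\leq\eta$. Let $C_H$ be the constant of Lemma \ref{l:harnack}. Fix $\Lambda\geq8\log C_H$, and let $\eta\leq e^{-2\Lambda}/2$ and $\lambda_0=\lambda e^{-\Lambda}/2$.

We claim that two paths as in the lemma with the same projection coincide. Near each of their points, both leaves continue as graphs over a disk of radius $\Lambda$ in the coordinate $\log z$. If the paths are different, then the difference $w$ of the heights never vanishes. The part of the projection between radii $r'<r$ has length at most $2\log(r/r')$ in this coordinate. Lemma \ref{l:harnack} therefore gives
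\[
|w(r)|\leq C_H\,(r/r')^{1/2}\,|w(r')|\leq2\,C_H\,(rr')^{1/2}\,.
\]
Letting $r'\to0$ proves the claim.

The rays from points of $\gamma_j$ that tend to $0$ subconverge to such a path, with $|x_3|\lesssim\eta|z|$. Continuing its leaf once around the $x_3$-axis gives a second path with the same projection. By the claim, the leaf closes up to a graph over $D_{\lambda_0}\setminus\{0\}$, and this graph contains all of the paths in question. The singularity at $0$ is removable. Since the argument applies for every small $\eta$, we have $\nabla\ell(0)=0$.
\end{proof}

For $p\in K$, write $L_p$ for this graph and let $\nu(p)$ be its normal line at $p$. Since leaves of $\cL$ do not cross, $\nu(p)$ does not depend on the subsequence.

\part{The drift of the axis}\label{p:2}

In this part we prove Theorem \ref{t:main}. Fix $\eta$ small. After a dilation, we may assume that $R$ is a fixed constant so large that Proposition \ref{p:axis} and Lemma \ref{l:leaf} hold at both $p$ and $q$ with $\lambda_0\geq20$. Take $p=0$ and $\nu(p)$ vertical. Constants will not depend on $h$ or $j$, and $o(1)$ refers to $j\to\infty$ with $h$ fixed. Set $T=\log(1/h)$.

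By (1) and (4), $|z(q)|\leq\eta|x_3(q)|$, and we may assume that $x_3(q)>0$. In particular $q\notin L_p$. The graphs $L_p$ and $L_q$ have bounded curvature, do not cross, and come within $h$ of each other. For $h$ small, they are therefore graphs of functions $\ell_p$ and $\ell_q$ over $D_{10}$. The maximum principle and the Harnack inequality give
\begin{equation}\label{e:gap}
0<\ell_q-\ell_p\lesssim h\,,\qquad|\nabla\ell_q-\nabla\ell_p|\lesssim h\qquad\text{on }D_5\,.
\end{equation}
Since $|\nabla\ell_p|\lesssim r$, this gives the first inequality in \eqref{e:main}.

Choose $p_j,q_j\in\gamma_j$ converging to $p,q$, and let $\gamma\subset\gamma_j$ be the arc between them. It lies in $B_{2h}$ and has length $\lesssim h$. Fix one side of $\gamma_j$, and let $\Sigma$ be the union of the rays that leave $\gamma$ on this side, stopped at $\{r=1\}$. This is a compact disk. Its boundary consists of $\gamma$, an \emph{outer arc} in $\{r=1\}$, and the two \emph{cuts}, which are the rays from $p_j$ and $q_j$. By Lemma \ref{l:leaf}, the cuts subconverge into $L_p$ and $L_q$, and away from $p$ and $q$ the surfaces converge smoothly along them. Let $\mm=\pm\nn$ be the normal of $\Sigma$ with $\mm_3\geq0$. The main estimate is:

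\begin{Pro}\label{p:half}
If $e$ is a horizontal unit vector, then
\[
\Big|\int_\gamma\langle e,(\mm-e_3)\times dX\rangle\Big|\lesssim h^2\log T+o(1)\,.
\]
\end{Pro}

The proof compares $\Sigma$ with a minimal foliation. The integral above is bounded by the total squared tilt of $\Sigma$ relative to the leaves, and this is bounded in turn by $h$ times the vertical flux. The number of sheets is unbounded as $j\to\infty$, so no fixed foliation will do. We choose one whose boundary follows the outer arc.

\section{The separation between the sheets}

The rays that leave $\gamma_j\cap\{|x_3|\leq3\}$ on our side meet $\{r=1\}$ in an embedded arc. By (3), this arc is part of a multi-valued graph $u(r,\theta)$, $1/2\leq r\leq2$, of slope $\leq\eta$. Its separation
\[
s(r,\theta)=u(r,\theta+2\pi)-u(r,\theta)
\]
never vanishes. After reversing $\theta$ if necessary, $s>0$. Let $J=[\theta_0,\theta_1]$ correspond to the outer arc.

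The sheets with $|\theta-\theta_0|\leq2T$ continue over $h/2\leq r\leq2$ and converge there to $L_p$. Likewise, those with $|\theta-\theta_1|\leq2T$ converge to $L_q$. The sheets in between are trapped by these, so by (3) they also continue over this annulus. Set $v=u-\ell_p$. By \eqref{e:gap} and interior estimates, for $j$ large,
\begin{equation}\label{e:v}
|v|\lesssim h\,,\qquad|\nabla v|\lesssim h/r\qquad\text{for }h\leq r\leq1,\ \dist(\theta,J)\leq3T/2\,.
\end{equation}

\begin{Lem}\label{l:sep}
For $\theta\in J$ we have $\int_h^1s(r,\theta)\,dr/r\lesssim h\log T$.
\end{Lem}

\begin{proof}
Let $d$ be the distance from $\log r$ to $\{-T,0\}$. By Lemma \ref{l:harnack}, $s(r,\theta)\leq C_H\,s(r,\theta+2\pi k)$ for all integers $0\leq k\leq d/(4\pi)$. The sum of the right sides telescopes, and is $\lesssim h$ by \eqref{e:v}. Thus $s(r,\theta)\lesssim h/(1+d)$. Now integrate.
\end{proof}

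Since $\Sigma_j$ is a minimal disk, there is a function $x_3^*$ on it with
\[
dx_3^*=\langle e_3,(\pm\nn)\times dX\rangle\,,\qquad x_3^*(p_j)=0\,,
\]
where the sign is the one that defines $\mm$. Let $y_p(z)$ be the corresponding function for $L_p$, with the upward normal and $y_p(0)=0$.

\begin{Lem}\label{l:flux}
On the outer arc, $|x_3^*-y_p|\lesssim h\log T$.
\end{Lem}

\begin{proof}
Set $\Psi_0=x_3^*-y_p$ on the graph of $u$. A point of this graph with $r=h$ is joined to $p_j$ by a path of length $\lesssim h$, which follows a ray and then $\gamma_j$. So $|\Psi_0|\lesssim h$ when $r=h$.

Put $F(a)=a/\sqrt{1+|a|^2}$. The form $d\Psi_0$ is dual to the rotation by $\pi/2$ of $\pm(F(\nabla u)-F(\nabla\ell_p))$. By \eqref{e:v} and $|\nabla\ell_p|\lesssim r$,
\[
|F(\nabla u)-F(\nabla\ell_p)-\nabla v|\lesssim(r^2+h^2/r^2)\,h/r\,.
\]
The integral of the right side over $h\leq r\leq1$ is $\lesssim h$. Hence $|\partial_\theta\Psi_0|\lesssim h$ and
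\[
\Psi_0(1,\theta)=\pm\int_h^1\partial_\theta v(r,\theta)\,\frac{dr}r+O(h)\,.
\]
Average over $[\theta,\theta+2\pi]$. This replaces $\partial_\theta v$ by $s/(2\pi)$, and Lemma \ref{l:sep} applies.
\end{proof}

\section{A foliation that follows the sheets}

\begin{Lem}\label{l:fol}
There is a smooth foliation of a region containing $\Sigma$ by minimal graphs over $\overline{D_1}$ with slope $\lesssim\eta$. Let $\xi$ be its upward unit normal, and let $\sigma(X)$ be the height over $z=0$ of the leaf through $X$. Let $y$ be the function that vanishes on $\{z=0\}$ and satisfies $dy=\langle e_3,\xi\times dX\rangle$ along each leaf. Then:
\begin{enumerate}
\item[(a)] $|\nabla\xi|+|\nabla y|\lesssim1$ and $|\nabla\sigma|\approx1$.
\item[(b)] As $j\to\infty$, one leaf converges in $C^1$ to $L_p$ and another to $L_q$.
\item[(c)] The integral of $|d\sigma|$ over the outer arc is $\lesssim h$.
\end{enumerate}
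\end{Lem}

\begin{proof}
Fix a smooth compactly supported $\chi_1\geq0$ on $\RR$ that has integral one and is positive on $[0,2\pi]$. Set $\chi(x)=\int_x^{x+2\pi}\chi_1$, so that $\sum_k\chi(x+2\pi k)=1$. Define functions on the unit circle by
\[
b(\theta,\Theta)=\sum_k\chi(\theta+2\pi k-\Theta)\,u(1,\theta+2\pi k)\,,
\]
for all $\Theta$ for which the sum makes sense. Summation by parts gives
\[
\partial_\Theta b=\sum_k\chi_1(\theta+2\pi k-\Theta)\,s(1,\theta+2\pi(k-1))\,.
\]
By the Harnack inequality and interior estimates, $\partial_\Theta b\approx s(1,\Theta)$ and its $C^3$ norm is $\lesssim s(1,\Theta)$. Also, $b(\cdot,\Theta)$ is within $C\eta$ of a constant in $C^3$.

Let $\ell(\cdot,\Theta)$ solve the minimal surface equation on $D_1$ with boundary values $b(\cdot,\Theta)$. Its first two derivatives are $\lesssim\eta$. Since $\partial_\Theta\ell$ solves the linearized equation, the maximum principle and Schauder estimates give
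\[
\partial_\Theta\ell\approx s(1,\Theta)\,,\qquad|\nabla\partial_\Theta\ell|\lesssim s(1,\Theta)\,.
\]
So these graphs form a foliation satisfying (a). They cover $\{r\leq1,\ |x_3|\leq1\}$, because $u(1,\cdot)$ runs from about $-3$ to about $3$ with slope $\leq\eta$. The leaves $\Theta=\theta_0$ and $\Theta=\theta_1$ give (b).

Along the outer arc, $\Theta=\Theta(\theta)$ is determined by $b(\theta,\Theta)=u(1,\theta)$. Since $b$ is an average of nearby sheets and the sheets are ordered, $|\Theta-\theta|\lesssim1$. It follows that $|\partial_\theta b-\partial_\theta u|\lesssim s$, and so $|\Theta'|\lesssim1$ and $|d\sigma/d\theta|\lesssim s(1,\theta)$. Finally, $\int_Js(1,\theta)\,d\theta\lesssim h$ by \eqref{e:v}.
\end{proof}

By (a) and (b), we have $|\xi-e_3|\lesssim h$ on $\gamma$. Moreover, $\mm-\xi\to0$ along the cuts away from $p$ and $q$. The parts of the cuts within $\delta$ of $p$ or $q$ have length $\lesssim\delta$. Thus
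\begin{equation}\label{e:cuts}
\int_{\text{cuts}}\big(|\mm-\xi|\,|dX|+|d\sigma|\big)=o(1)\,.
\end{equation}

\begin{Lem}\label{l:tilt}
$\int_\Sigma|\mm-\xi|^2\lesssim h^2\log T+o(1)$.
\end{Lem}

\begin{proof}
Set $\Psi=x_3^*-y$ on $\Sigma$. Since $\mm_3\geq0$ and $\xi_3\geq1/2$, formula \eqref{e:id1} and Stokes' theorem give
\[
\int_\Sigma|\mm-\xi|^2\lesssim\int_\Sigma d\Psi\wedge d\sigma\leq\int_{\partial\Sigma}|\Psi|\,|d\sigma|\,.
\]
On $\gamma$ we have $|\Psi|\lesssim h$ and $\int|d\sigma|\lesssim h$. The cuts contribute $o(1)$ by \eqref{e:cuts}. On the outer arc, (a)--(c) give $|y-y_p|\lesssim h$, so $|\Psi|\lesssim h\log T$ by Lemma \ref{l:flux}. Now use (c).
\end{proof}

\section{Proof of Theorem \ref{t:main}}

\begin{proof}
(of Proposition \ref{p:half}). Let $\phi(r)$ be a cutoff that is $1$ for $r\leq1/2$ and $0$ near $r=1$. The vector field $Y=\phi\,(e-\langle e,\xi\rangle\,\xi)$ is tangent to the leaves, and $|Y|+|\nabla Y|\lesssim1$. Set $Q=\langle Y,(\mm-\xi)\times dX\rangle$. By \eqref{e:id2} and Lemma \ref{l:tilt},
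\[
\Big|\int_{\partial\Sigma}Q\Big|\lesssim h^2\log T+o(1)\,.
\]
The form $Q$ vanishes on the outer arc, and the cuts contribute $o(1)$ by \eqref{e:cuts}. On $\gamma$, which has length $\lesssim h$, we have $Y=e+O(h)$ and $\xi=e_3+O(h)$.
\end{proof}

\begin{proof}
(of Theorem \ref{t:main}). Apply Proposition \ref{p:half} to both sides of $\gamma$. Along $\gamma$ the two choices of $\mm$ are $\nn$ and $-\nn$, so they cancel when we add the integrals. This leaves
\[
|\langle e,e_3\times(q_j-p_j)\rangle|\lesssim h^2\log T+o(1)
\]
for every horizontal unit vector $e$. Letting $j\to\infty$ gives the second inequality in \eqref{e:main}. The first came from \eqref{e:gap}.
\end{proof}

\begin{proof}
(of Corollary \ref{c:main}). Take $\nu(p)$ vertical. By \eqref{e:main}, near $p$ the set $K$ is the graph $z=g(x_3)$ of a function on a closed subset of $\RR$. If $g_1$ denotes the slope of $\nu$, then
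\[
|g_1(t)-g_1(t')|\lesssim|t-t'|\,,\qquad|g(t')-g(t)-g_1(t)(t'-t)|\lesssim|t-t'|\,\omega(|t-t'|)\,.
\]
Since $\omega$ is increasing and concave near $0$, Whitney's extension theorem (chapter VI of \cite{St}) extends $g$ to a function whose derivative has modulus $C\omega$.
\end{proof}

\part{Disks whose axis drifts}\label{p:3}

In this part we prove Theorem \ref{t:ex}. The examples are helicoids whose pitch and tilt are holomorphic functions. The pitch is tiny except in a sequence of windows, which become the gaps of $K$, and the sheets tilt slightly inside each window. Variable pitch along a straight axis was used in \cite{CM4}, and variable tilt with constant pitch in \cite{MeWe}. The drift comes from changing both at once.

\section{An embeddedness criterion}

Write $t=x+i\theta$. Let $P,S_+,S_-$ be holomorphic near a region $\Omega=\{|x|\leq x_*(\theta)\}$, where $x_*\geq1$ is continuous, and suppose that
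\begin{equation}\label{e:sym}
P(-\bar t)=\overline{P(t)}\,,\qquad S_-(-\bar t)=\overline{S_+(t)}\,.
\end{equation}
For $\varphi\in\RR$ put $\zeta=e^{t+i\varphi}$ and
\[
\alpha=\frac{P\,(\zeta+iS_-)^2}\zeta\,,\quad\beta=\frac{P\,(S_+\zeta-i)^2}\zeta\,,\quad\mu=\frac{P\,(\zeta+iS_-)(S_+\zeta-i)}\zeta\,.
\]
Since $\alpha\beta=\mu^2$, the equations
\[
dz=\alpha\,dt-\overline{\beta\,dt}\,,\qquad dx_3=2\Re(\mu\,dt)\,,\qquad X_\varphi(0)=0
\]
define a conformal minimal map $X_\varphi$ on $\Omega$ with conformal factor $|\alpha|+|\beta|$. For constant real $P$ and $S_\pm=0$ it is a helicoid.

By \eqref{e:sym}, the \emph{axis} $X_\varphi(i\theta)=(z_0(\theta),h_0(\theta))$ does not depend on $\varphi$ and satisfies
\begin{equation}\label{e:axis}
z_0'=-4P\,\overline{S_+}\,,\qquad h_0'=2P\,(1-|S_+|^2)\,.
\end{equation}
Replacing $t$ by $-\bar t$ changes $(\alpha,\beta,\mu)$ into $(\bar\beta,\bar\alpha,-\bar\mu)$ evaluated with $-\zeta$ in place of $\zeta$. Integrating in $x$ from the axis gives
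\begin{equation}\label{e:mirror}
X_0(-\bar t)=X_\pi(t)\,.
\end{equation}

\begin{Pro}\label{p:emb}
Given $C_0$, there exist $\kappa,r_0>0$ so: Suppose that $\inf_\Omega\Re P>0$ and that $|P|e^x\leq1$ for $0\leq x\leq x_*$, with equality at $x=x_*$. Suppose also that for $0\leq x\leq x_*$
\begin{align*}
&\text{(i)}\ \ |P'|\leq\kappa\Re P\,,&&\text{(ii)}\ \ P(i\theta)\leq C_0\Re P(x+i\theta)\,,\\
&\text{(iii)}\ \ |S_\pm|\,|P|\leq\kappa\Re P\,,&&\text{(iv)}\ \ |S_+'|\,(|P|e^x)^{1/2}\leq\kappa\Re P\,.
\end{align*}
Then the part of $X_0$ in $B_{r_0}$ that is connected to $t=0$ is a properly embedded disk, and $|A|\approx1/P$ along its axis.
\end{Pro}

\begin{proof}
By (iii) and \eqref{e:sym}, $|S_\pm|\leq\kappa$ and $X_0$ is an immersion. Its Gauss map is $(S_+\zeta-i)/(\zeta+iS_-)$. On the axis $|S_\pm'|\leq\kappa$ by (iv), so this map and its derivative have modulus $1+O(\kappa)$. This gives $|A|\approx1/P$ there.

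For $x\geq0$ define $\Xi(x,\psi,\theta)=X_{\psi-\theta}(x+i\theta)$, so that $\zeta=e^{x+i\psi}$. We restrict to the interval of $\theta$ where $|h_0|\leq1$. It is compact, and on it $|z_0|\lesssim\kappa$. We will show that for each $\theta$ the map $\Xi(\cdot,\cdot,\theta)$ gives a graph over $D_{1/4}$, and that these graphs move strictly upward as $\theta$ increases.

Write $\rho=\Re P$. Integrals below are over $0\leq x'\leq x$ with $\psi$ and $\theta$ fixed. By (i), $|P|$ and $\rho$ change by a factor of at most $e^{\kappa|x-x'|}$ between $x'$ and $x$.

First we consider the horizontal part. We have $\partial_xz=\alpha-\bar\beta=P\zeta+\bar P/\bar\zeta+O(\kappa|P|e^x)$, and $P$ is real at $x=0$. Using (i), and then integrating from the axis,
\begin{equation}\label{e:hor}
\begin{gathered}
\partial_xz=2Pe^{i\psi}\cosh x\,(1+O(\kappa))\,,\qquad\partial_\psi z=2iPe^{i\psi}\sinh x\,(1+O(\kappa))\,,\\
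z-z_0=2Pe^{i\psi}\sinh x\,(1+O(\kappa))\,.
\end{gathered}
\end{equation}
Thus $(x,\psi)\mapsto z$ is an orientation preserving local diffeomorphism for $x>0$, and the circle $x=x_*$ winds once around $D_{1/4}$. Counting degrees, each point of $D_{1/4}\setminus\{z_0\}$ has exactly one preimage. So we get a graph $x_3=G(z,\theta)$ over $D_{1/4}$. The function $G$ is continuous, and smooth where $z\neq z_0(\theta)$.

With $x$ and $\psi$ fixed, $\partial_\theta z=i(\alpha+\bar\beta)-\partial_\psi z$. By (iii), the terms in this expression that contain $S_\pm$ are $O(\kappa\rho e^x)$. The others are
\[
i\,(P\zeta-\bar P/\bar\zeta)-i\int(P\zeta+\bar P/\bar\zeta)\,dx'=i\int(P'\zeta-\overline{P'}/\bar\zeta)\,dx'\,.
\]
Hence (i) gives
\begin{equation}\label{e:dz}
|\partial_\theta z|\lesssim\kappa\,\rho\,e^x\,.
\end{equation}

Next we consider the height. Fix a point $(x,\psi,\theta)$, let $a$ be the value of $S_+$ there, and use the tilted height $H=(1-|a|^2)\,x_3-2\Re(az)$. On each $X_\varphi$,
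\[
dH=2\Re\big(P\,(E_+\zeta-iE_0+E_-/\zeta)\,dt\big)\,,
\]
where
\begin{gather*}
E_+=(S_+-a)(1+\bar aS_+)\,,\qquad E_-=(S_--\bar a)(1+aS_-)\,,\\
E_0=(1+aS_-)(1+\bar aS_+)-(S_+-a)(S_--\bar a)\,.
\end{gather*}
At our point $E_+=0$, so $|\partial_xH|\lesssim|P|$. Integrating from the axis, we get $\partial_\psi H=2\Re\int iP\,(E_+\zeta-E_-/\zeta)\,dx'$. Write $S_+-a$ as an integral of $S_+'$ and exchange the order of integration. By (iv) and $|P|e^x\leq1$,
\[
\int|P|\,|E_+|\,e^{x'}\,dx'\lesssim\int|S_+'|\,|P|\,e^{x'}\,dx'\leq\kappa\int\rho\,(|P|e^{x'})^{1/2}\,dx'\lesssim\kappa\,\rho(x)\min(1,x)\,.
\]
By (i) and (ii), $\int|P|\,|E_-|\,e^{-x'}dx'\lesssim\kappa P(i\theta)\min(1,x)$, which has the same bound. Thus
\[
|\partial_\psi H|\lesssim\kappa\,\rho\,\min(1,x)\,.
\]
By \eqref{e:hor}, the gradient of $H$ along the graph, as a function of $z$, is therefore $O(e^{-x})$ at our point. In particular, $|\nabla_zG|\lesssim1$. Moreover, by (iii),
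\[
\partial_\theta H=2\Re\big(PE_0+iPE_-/\zeta\big)-\partial_\psi H=2\rho+O(\kappa\rho)\,.
\]
Combining these estimates with \eqref{e:dz}, the derivative in $\theta$ at fixed $z$ is
\[
(1-|a|^2)\,\partial_\theta G=\partial_\theta H-\langle\nabla_zH,\partial_\theta z\rangle=2\rho+O(\kappa\rho)>0\,.
\]
Since $z_0$ is real analytic, the set where $z_0(\theta)=z$ is either discrete or everything, and in the latter case $G=h_0$. So $G(z,\cdot)$ is strictly increasing for every $z\in D_{1/4}$.

By \eqref{e:mirror}, the two halves of $X_0$ are the subsets $\psi=\theta$ and $\psi=\theta+\pi$ of $\Xi$. It follows that $X_0$ is injective over $D_{1/4}$. For $r_0$ small, neither the curves $|x|=x_*$ nor the graphs with $|h_0|=1$ meet $\overline{B_{r_0}}$. This gives properness. Finally, each component of $X_0^{-1}(B_{r_0})$ is simply connected by the maximum principle.
\end{proof}

\section{The pitch and the tilt}

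Let $\Phi(w)=(2\pi)^{-1/2}\int_{-\infty}^we^{-v^2/2}\,dv$. This is an entire function, and
\begin{equation}\label{e:Phi}
|\Phi(w)|\leq e^{(\Im w)^2/2}\,\Phi(\Re w)\,,\qquad\Phi(w)+\Phi(-w)=1\,.
\end{equation}
Let $\delta>0$ be small and $T_0$ large. For $k\geq1$ set $T_k=2^kT_0$, $W_k=T_k^{3/4}$, $m_k=W_ke^{-T_k}$, and
\[
P_k(t)=\frac{m_k}{T_k+W_k-t}+\frac{m_k}{T_k+W_k+t}\,,\qquad S_{k,\pm}(t)=\delta\,m_k\,\Phi\Big(\frac{t\mp T_k}{iW_k}\Big)\,.
\]
Given $j\geq1$ and $\epsilon>0$, put $\theta_k=\epsilon^{-1}\sum_{l\geq k}m_l$ and
\begin{equation}\label{e:data}
P(t)=\epsilon+\sum_{k=1}^jP_k(t-i\theta_k)\,,\qquad S_\pm(t)=\sum_{k=1}^jS_{k,\pm}(t-i\theta_k)\,.
\end{equation}
These satisfy \eqref{e:sym}. The $\theta_k$ decrease with $k$, and they move far apart as $\epsilon\to0$.

\begin{Lem}\label{l:data}
There exist $C_0,\delta,T_0$ so: For every $j$ and all $\epsilon\leq\epsilon(j)$, the functions \eqref{e:data} satisfy the hypotheses of Proposition \ref{p:emb}.
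\end{Lem}

\begin{proof}
We first estimate the $k$-th terms. Drop the index from $T,W,m$, measure $\theta$ from $\theta_k$, and let $x\geq0$. Set $d=T-x$ and $\vartheta=1+|\theta|/W$.

The \emph{near zone} is $\{|\theta|\leq T^2,\ x\leq T+W/2\}$. There both denominators of $P_k$ have real part at least $W/2$, so
\begin{equation}\label{e:near}
|P_k'|\lesssim\frac{\Re P_k}W\,,\quad|P_k|\lesssim\min\Big(\frac mW,\ \vartheta\Re P_k\Big)\,,\quad\Re P_k\gtrsim\frac m{\vartheta^2\,(W+d)}\,.
\end{equation}
By \eqref{e:Phi}, we also have there
\begin{equation}\label{e:nearS}
|S_{k,\pm}|\leq me^{5\sqrt T}\leq\sqrt m\,,\qquad|S_{k,+}'|\leq\frac{\delta m}W\exp\Big(\frac{d^2-\theta^2}{2W^2}\Big)\,.
\end{equation}
The \emph{far zone} is $\{|\theta|\geq T^2,\ x\leq|\theta|/4\}$. There $P_k=2m(T+W)/((T+W)^2-t^2)$ and \eqref{e:Phi} give
\begin{equation}\label{e:far}
\begin{gathered}
|P_k|\approx\Re P_k\approx mT/\theta^2\,,\qquad|P_k'|\lesssim\Re P_k/|\theta|\,,\\
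|S_{k,\pm}-\delta m\,1_{\{\theta>0\}}|+W|S_{k,+}'|\lesssim\delta m\,e^{-\theta^2/(4W^2)}\,.
\end{gathered}
\end{equation}
In both zones,
\begin{equation}\label{e:both}
\Re P_k\gtrsim mT/(T^2+\theta^2)\gtrsim P_k(i\theta)\,.
\end{equation}

Now start on the axis and increase $x$. As long as we remain in a zone of every term, all terms of $P$ have positive real part. If also $|P|e^x\leq1$, then \eqref{e:both} gives $x\leq T+\log(T^2+\theta^2)+C$ for each $k$. For $T_0$ large, this keeps us strictly inside the bounds on $x$ that define the zones. Since $\Re P\geq\epsilon$, we reach a first value $x_*(\theta)$ where $|P|e^x=1$. It is at least $1$, and it is continuous because $|P|e^x$ will be strictly increasing by (i).

Summing over $k$, \eqref{e:both} gives (ii) with an absolute constant $C_0$. This fixes $\kappa$. Next, \eqref{e:near} and \eqref{e:far} give (i) for $T_0$ large.

For $\epsilon$ small, a point is in the near zone of at most one term. If it is in none, then $|P|\lesssim\Re P$ and $|S_\pm|\lesssim m_1$. Suppose that it is in the near zone of the $k$-th term. Then $|P|\lesssim T_k^2\Re P$. By \eqref{e:far}, the terms $l>k$ of $S_\pm$ add up to $O(m_k)$, and the terms $l<k$ tend to $0$ with $\epsilon$. Thus $|S_\pm|\lesssim\sqrt{m_k}$. In either case (iii) holds for $T_0$ large.

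For (iv), it suffices to show that $|S_{k,+}'|\,(|P|e^x)^{1/2}\lesssim\delta\Re P_k$ for each $k$, and then to take $\delta$ small. In the far zone this follows from \eqref{e:far} and $|P|e^x\leq1$. In the near zone with $d\leq0$, it follows in the same way from \eqref{e:near} and \eqref{e:nearS}, since $|d|\leq W/2$. In the near zone with $0\leq d\leq T$, we have $|P|\lesssim m/W$ for $\epsilon$ small, so $|P|e^x\lesssim e^{-d}$. Since $d^2/(2W^2)\leq d/4$, we get
\[
|S_{k,+}'|\,(|P|e^x)^{1/2}\lesssim\frac{\delta m}W\,e^{-d/4}\,e^{-\theta^2/(2W^2)}\lesssim\frac{\delta m}{\vartheta^2\,(W+d)}\lesssim\delta\Re P_k\,.\qedhere
\]
\end{proof}

The next lemma computes the drift across one window.

\begin{Lem}\label{l:drift}
$\Im\int_\RR P_k(i\theta)\,S_{k,+}(i\theta)\,d\theta\gtrsim\delta\,m_k^2\log T_k$.
\end{Lem}

\begin{proof}
Drop the index from $T,W,m$. The integrand is holomorphic in $0\leq x\leq T$ and decays like $\theta^{-2}$, so we may integrate along $x=T$ instead. There $S_{k,+}=\delta m\,\Phi(\theta/W)$ is real, and
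\[
\Im P_k(T+i\theta)=m\,\Big(\frac\theta{W^2+\theta^2}-\frac\theta{(2T+W)^2+\theta^2}\Big)
\]
is odd and is positive for $\theta>0$. The imaginary part of the integral is thus
\[
\delta m\int_0^\infty\big(2\Phi(\theta/W)-1\big)\,\Im P_k(T+i\theta)\,d\theta\gtrsim\delta m\int_W^\infty\Im P_k(T+i\theta)\,d\theta\,.
\]
The last integral is at least $m\log(T/W)=\frac14\,m\log T$.
\end{proof}

\section{Proof of Theorem \ref{t:ex}}

\begin{proof}
(of Theorem \ref{t:ex}). Fix $j$ and let $\epsilon\to0$. By Proposition \ref{p:emb} and Lemma \ref{l:data}, we get properly embedded minimal disks in $B_{r_0}$. We follow their axes using \eqref{e:axis}. Call $\{|\theta-\theta_k|\leq\epsilon^{-3/4}\}$ the $k$-th window.

Outside the windows, $P(i\theta)\leq2\epsilon$, so $|A|\gtrsim1/\epsilon$ along the axis. Between windows $k+1$ and $k$, the function $S_+$ converges uniformly to the real constant $\delta\sum_{k<l\leq j}m_l$, and $\int P\,d\theta\to m_k$. So this part of the axis converges to a segment of length $\approx m_k$ on which $x_2$ is constant. The same is true between $\theta=0$ and the $j$-th window.

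Across the $k$-th window, $\int P\,d\theta\to2\pi m_k$. So the two ends of this part of the axis are at distance $\approx m_k$. In this window, the terms of $S_+$ other than the $k$-th converge to real constants. By \eqref{e:axis} and Lemma \ref{l:drift}, the change in $x_2=\Im z_0$ converges to
\[
4\Im\int_\RR P_k(i\theta)\,S_{k,+}(i\theta)\,d\theta\gtrsim\delta\,m_k^2\log T_k\,.
\]

Choose $\epsilon_j\leq m_j^3$ so small that all of these limits are attained to within $m_j^3$, and let $\Sigma_j$ be the resulting disk. Pass to a subsequence so that the segments converge and the blow up set $K$ is defined. For $k$ large, $K$ contains the limit $I_k$ of the segments below the $k$-th window. Let $p_k$ be the top of $I_k$ and $q_k$ the bottom of $I_{k-1}$. Then $|p_k|\lesssim m_k$, so $0\in K$, and $h_k=|p_k-q_k|\approx m_k$. The coordinate $x_2$ is constant on the line through $I_k$, while
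\[
x_2(q_k)-x_2(p_k)\gtrsim\delta\,m_k^2\log T_k\approx\delta\,h_k^2\log\log(1/h_k)\,.
\]
Dilating $B_{r_0}$ to $B_1$ completes the proof.
\end{proof}

\appendix

\section{The Harnack inequality and two identities}

We collect here the elementary facts that were used in Parts \ref{p:1} and \ref{p:2}.

\begin{Lem}\label{l:harnack}
There exists $C_H>1$ so: Let $u_1<u_2$ be multi-valued minimal graphs of slope $\leq1$, defined over a disk of any radius in the coordinate $\log z$. Then $\sup(u_2-u_1)\leq C_H\inf(u_2-u_1)$ on the concentric disk of half the radius.
\end{Lem}

\begin{proof}
The difference solves a uniformly elliptic equation in divergence form with no lower order terms. In two dimensions, a conformal change of coordinates preserves this form and the ellipticity constants. Now apply Moser's Harnack inequality, theorem 8.20 of \cite{GT}.
\end{proof}

In the next lemma, $\xi$ is the unit normal of a minimal foliation and $\sigma$ is constant on the leaves with $\nabla\sigma=|\nabla\sigma|\,\xi$. The surface $\Sigma$ is minimal and is oriented by the unit normal $\mm$, and $dS$ is its area form.

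\begin{Lem}
If $d\Psi=\langle e_3,(\mm-\xi)\times dX\rangle$ on $\Sigma$, up to a multiple of $d\sigma$, then
\begin{equation}\label{e:id1}
d\Psi\wedge d\sigma=\tfrac12\,|\nabla\sigma|\,(\mm_3+\xi_3)\,|\mm-\xi|^2\,dS\,.
\end{equation}
If $Y$ is a vector field tangent to the leaves, then on $\Sigma$
\begin{equation}\label{e:id2}
\big|d\langle Y,(\mm-\xi)\times dX\rangle\big|\lesssim\big(|\nabla Y|+|Y|\,|\nabla\xi|\big)\,|\mm-\xi|^2\,.
\end{equation}
\end{Lem}

\begin{proof}
On $\Sigma$ we have $\langle a,dX\rangle\wedge\langle b,dX\rangle=\langle a\times b,\mm\rangle\,dS$. Taking $a=e_3\times(\mm-\xi)$ and $b=\xi$ gives $(1-\langle\mm,\xi\rangle)(\mm_3+\xi_3)\,dS$. This is \eqref{e:id1}.

Since $\Sigma$ is minimal, $d\langle Y,\mm\times dX\rangle=-\dv_\Sigma Y\,dS$. Since the leaves are minimal, $\dv\xi=0$ and $\curl(\xi\times Y)=(\dv Y)\,\xi+\nabla_Y\xi-\nabla_\xi Y$. The form in \eqref{e:id2} is therefore $-\Gamma(\mm)\,dS$, where
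\[
\Gamma(\mm)=\dv Y-\langle\nabla_{\mm}Y,\mm\rangle-\langle(\dv Y)\,\xi+\nabla_Y\xi-\nabla_\xi Y,\mm\rangle\,.
\]
We have $\Gamma(\xi)=0$. The derivative of $\Gamma$ at $\xi$ in a direction $w\perp\xi$ is
\[
-\langle\nabla_wY,\xi\rangle-\langle\nabla_Y\xi,w\rangle=\langle\nabla_w\xi,Y\rangle-\langle\nabla_Y\xi,w\rangle\,,
\]
which vanishes because the second fundamental form of the leaf is symmetric. Taylor's theorem on the unit sphere gives \eqref{e:id2}.
\end{proof}

\end{document}
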